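\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fm}{\mathfrak{m}}
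\newcommand{\fa}{\mathfrak{a}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\eh}{\mathrm{\acute{e}h}}
\newcommand{\pe}{\mathrm{pro\acute{e}t}}
\newcommand{\Ainf}{\mathrm{A_{inf}}}
\newcommand{\Bp}{\mathrm{B_{dR}^+}}
\newcommand{\Bdr}{\mathrm{B_{dR}}}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{Functorial Hodge--Tate decomposition for rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

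\begin{abstract}
Let $K$ be a complete algebraically closed extension of $\Q_p$. We lift all proper rigid spaces over $K$ to $\Bp$ by a single functor. This gives a Hodge--Tate decomposition and a de Rham comparison that are multiplicative and functorial for all morphisms of proper rigid spaces, with arbitrary singularities. We then decompose $R\nu_*\hO_X$ for every $X$ that is proper over an affinoid, which implies a conjecture of Guo. Finally, we show that a functorial decomposition cannot be Galois equivariant over $\C_p$, and that none exists for the spaces proper over a disc.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Goals and main results}
For a compact K\"ahler manifold, Hodge theory gives more than the degeneration of a spectral sequence. It gives a decomposition of the cohomology that respects cup products and all holomorphic maps. This article is about the $p$-adic counterpart of the stronger statement.

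Fix a complete algebraically closed non-archimedean extension $K$ of $\Q_p$. For a rigid space $X$ over $K$, let $\nu:X_\pe\to X_\et$ and $\pi_X:X_\eh\to X_\et$ be the projections from the pro-\'etale site and from the $\eh$ site of \cite{Guo23}. Put $\uO^j_X=R\pi_{X*}\Omega^j_\eh$. This is the rigid analytic Du Bois complex, and it equals $\Omega^j_X$ when $X$ is smooth. The complex $R\nu_*\hO_X$ has an increasing \emph{Hodge--Tate filtration} with graded pieces $\uO_X^j(-j)[-j]$. Building on the smooth case, due to Faltings \cite{Fal88}, Scholze \cite{Sch13a,Sch13b} and Bhatt--Morrow--Scholze \cite{BMS18}, Guo proved the following.

\begin{theorem}[{\cite[Theorems 1.1.3, 1.1.4]{Guo23}}]\label{guo}
For a proper rigid space $X$ over $K$, the spectral sequence
\[
E_2^{i,j}=\rH^i(X_\eh,\Omega^j_\eh)(-j)\Longrightarrow \rH^{i+j}(X_\et,\Q_p)\otimes_{\Q_p}K
\]
degenerates at $E_2$. Suppose moreover that $X=Y_K$, with $Y$ defined over a complete discretely valued subfield with perfect residue field. Then the filtration on the abutment splits functorially in $Y$, and the splitting comes from a de Rham comparison isomorphism.
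\end{theorem}

Over $K$ itself, the splitting in \cite[Theorem 7.4.9]{Guo23} is built from a lift to $\Bp/\xi^2$ of a truncated smooth hypercovering. The lift is chosen separately for each $X$, and the splitting is functorial only for maps between the chosen lifts. The later versions with coefficients \cite{Heu23,CL25} and with logarithmic poles \cite{Sha25} depend on a lift in the same way. For algebraic varieties there is a well-known remedy, which is to base change along a ring section of $\theta:\Bp\to K$. Such a section is never continuous, so it cannot be applied to the power series that define a rigid space.

Our goal is to remove the discretely valued subfield from the second half of Theorem \ref{guo}, and to do so at the level of sheaves of algebras. Below, derived categories are $\infty$-categories, commutative algebras in them are $E_\infty$-algebras, and functoriality includes the higher coherences.

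\begin{definition}\label{def HT}
A \emph{Hodge--Tate decomposition} of a rigid space $X$ is an equivalence of filtered commutative $\cO_X$-algebras
\[
\Phi:\bigoplus_{j\geq 0}\uO_X^j(-j)[-j]\xrightarrow{\ \sim\ } R\nu_*\hO_X
\]
that is the identity on graded pieces. The source is filtered by its partial sums.
\end{definition}

Let $k=\cO_K/\fm_K$. We fix a ring section $k\to\cO_{K^\flat}$, which makes $W=W(k)$ a subring of $\Ainf$ and of $\cO_K$. We call a ring section $s:K\to\Bp$ of $\theta$ \emph{analytic} if
\[
s\bigl(f(a_1,\dots,a_r)\bigr)=f\bigl(s(a_1),\dots,s(a_r)\bigr)
\]
for all $r\geq0$, all $f\in W[[T_1,\dots,T_r]]$ and all $a_1,\dots,a_r\in\fm_K$.

\begin{theorem}[Functorial Hodge--Tate decomposition]\label{main}
Analytic sections exist. Each analytic section $s$ determines the following data for all proper rigid spaces $X$ over $K$, functorially for all morphisms between them.
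\begin{enumerate}[(i)]
\item A flat lift $X_s$ of $X$ to $\Bp$.
\item A Hodge--Tate decomposition of $X$. In particular there are isomorphisms
\[
\rH^n(X_\et,\Q_p)\otimes_{\Q_p}K\cong\bigoplus_{i+j=n}\rH^i(X_\eh,\Omega^j_\eh)(-j)
\]
that split the Hodge--Tate filtration and commute with cup products and all pullbacks.
\item An equivalence of filtered commutative $\Bdr$-algebras
\[
R\Gamma(X_\eh,\Omega^\bullet_\eh)\otimes_{K,s}\Bdr\simeq R\Gamma(X_\et,\Q_p)\otimes_{\Q_p}\Bdr,
\]
whose $0$-th graded piece is obtained from (ii) by taking global sections.
\end{enumerate}
\end{theorem}

Since (ii) and (iii) hold for complexes, they pass to arbitrary diagrams of proper spaces. For example, they apply to the relative cohomology of a pair, and to equivariant cohomology for any group of automorphisms, finite or not. Since (ii) is $\cO_X$-linear, it can also be restricted to open subspaces and tensored with vector bundles.

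Next we weaken the properness hypothesis.

\begin{theorem}[Decomposition over an affinoid]\label{local}
Let $S$ be an affinoid rigid space over $K$. Every rigid space that is proper over $S$ has a Hodge--Tate decomposition. The decompositions can be chosen compatibly on any diagram of proper $S$-spaces indexed by a finite partially ordered set.
\end{theorem}

The case $X=S$ implies Conjecture 1.2.7 of \cite{Guo23}. In that paper, the vanishing below is proved for locally compactifiable spaces.

\begin{corollary}\label{conj}
For every rigid space $X$ over $K$, the spectral sequence
$R^i\pi_{X*}\Omega^j_\eh(-j)\Rightarrow R^{i+j}\nu_*\hO_X$
degenerates at $E_2$, and $R^i\pi_{X*}\Omega^j_\eh=0$ for $i+j>\dim X$.
\end{corollary}

One would like a decomposition in Theorem \ref{main} that involves no choice, and one in Theorem \ref{local} that works for all diagrams. Neither exists. Indeed, a functorial decomposition gives $K$-linear left inverses
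\[
\rho_X:\rH^2(X_\pe,\hO_X)\longrightarrow \rH^2(X_\eh,\cO_\eh)
\]
of the edge maps, commuting with pullbacks. We call such a family a \emph{natural retraction}.

\begin{theorem}[Sharpness]\label{sharp}
\leavevmode
\begin{enumerate}[(i)]
\item Let $K=\C_p$ and let $G$ be an open subgroup of $\Gal(\overline{\Q}_p/\Q_p)$. No natural retraction on the projective rigid spaces over $K$ commutes with base change along all elements of $G$.
\item Let $K$ be arbitrary and let $S$ be the closed unit disc. There is no natural retraction on the category of projective $S$-spaces.
\end{enumerate}
\end{theorem}

\subsection{Ideas of proof}
The ring $\cO_K$ is a directed union of complete noetherian local subrings $\Lambda$, and a section is analytic when it is $W$-linear and continuous on each of them. At each order in $\xi$, the continuous lifts of a given $\Lambda$ form a nonempty affine space of finite dimension. Linear compactness then gives a compatible choice for all $\Lambda$.

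By the spreading out theorem of Conrad and Gabber, in the form of \cite[Proposition 13.15]{BMS18}, a proper flat formal scheme over $\cO_K$ comes from some $\Lambda$. Guo extends the argument to truncated hypercoverings in \cite[Proposition 7.4.4]{Guo23}. We use the same deformation theory to descend morphisms, so that base change along $s$ becomes a functor on all proper spaces.

A lift of a smooth space splits $R\nu_*\hO$ by \cite[Proposition 7.2.5]{Guo23}. We need a strictly functorial and multiplicative form of this fact. We obtain it from the Higgs--Tate algebra of the lift, a construction that goes back to Hyodo \cite{Hyo89} and Abbes--Gros \cite{AGT16}; see also \cite{Heu23}. For the de Rham comparison, the new ingredient is a complex of differential forms defined over the rings $\Lambda$. The discontinuous map $s$ can be applied to these forms, and they still compute Hodge cohomology. A singular space is treated by taking the limit over all smooth proper spaces that map to it.

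For Theorem \ref{local}, the obstruction to lifting a finite smooth diagram lies in a finite $\cO(S)$-module. The infinitesimal neighbourhoods of the fibres are proper over $K$, so they lift by Theorem \ref{main}(i). The obstruction therefore dies in every completion. For Theorem \ref{sharp}, we apply a natural retraction to relative Chern classes along a nodal cubic, and obtain a section of $\theta$ with impossible properties.

Section \ref{sec lift} constructs the lifting functor, and Section \ref{sec smooth} treats smooth spaces. Section \ref{sec descent} contains the descent arguments, and Section \ref{sec affinoid} the obstruction theory over an affinoid. Theorem \ref{sharp} is proved in Section \ref{sec sharp}, and the other results are assembled in Section \ref{sec final}. Rigid spaces are viewed as adic spaces \cite{Hub96}, and their differential forms are continuous.

\section{Functorial lifts}\label{sec lift}
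In this section we construct analytic sections and prove Theorem \ref{main}(i).

\subsection{Lifts of rigid spaces}
Let $\xi$ generate the kernel of $\theta:\Ainf\to\cO_K$. The ring $B_n=\Bp/\xi^n=(\Ainf/\xi^n)[1/p]$ is a Banach $\Q_p$-algebra. We identify $\xi^jB_{j+1}$ with $K(j)$, so that $\epsilon\in\Z_p(1)$ corresponds to $[\epsilon]-1\in\xi B_2$. The subrings
\[
B_{n,c}=(\Ainf/\xi^n)[\xi/p^c],\qquad c\geq0,
\]
are open and bounded, and their union is $\theta^{-1}(\cO_K)$. The kernel of $B_{n,c}\to\cO_K$ is nilpotent. Hence every lift to $B_n$ of an element of $\fm_K$ is topologically nilpotent in some $B_{n,c}$, and power series over $W$ can be evaluated at such lifts.

A \emph{lift} of a rigid space $X$ to $B_n$ is an adic space $X_n$, flat and locally of finite type over $B_n$, whose reduction modulo $\xi$ is identified with $X$. It has the same topological space and the same \'etale site as $X$. A lift to $\Bp$ is a compatible system $(X_n)_n$. By flatness, a map between lifts is an isomorphism if its reduction is.

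We call an affinoid $\Spa R$ \emph{toric} if it has a map to a torus $\Spa K\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ that is a composite of rational embeddings and finite \'etale maps. The toric open subsets form a basis of any smooth rigid space. Lifting these maps one at a time gives a flat $B_n$-algebra $\wt R$ with the usual infinitesimal lifting property:
\begin{itemize}
\item[(L)] Let $D$ be a Banach $B_n$-algebra in which $\xi D$ is closed. Every continuous $K$-algebra map $R\to D/\xi$ lifts to a continuous $B_n$-algebra map $\wt R\to D$. The lifts of the images of the $T_j$ can be prescribed, and they determine the map.
\end{itemize}
This holds because invertibility, power-boundedness and sections of finite \'etale algebras are insensitive to closed nilpotent ideals. In particular, every lift of $\Spa R$ is isomorphic to $\Spa\wt R$.

\subsection{Analytic sections}
\begin{definition}
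A subring $\Lambda\subset\cO_K$ is \emph{small} if it is the image of the evaluation map $W[[T_1,\dots,T_r]]\to\cO_K$ at some $a_1,\dots,a_r\in\fm_K$.
\end{definition}

A small subring is a complete noetherian local domain with residue field $k$, and we give it the $\fm_\Lambda$-adic topology. The small subrings form a directed set, with union $W+\fm_K=\cO_K$. A ring section $s$ is analytic exactly when it is $W$-linear and all the induced maps $\Lambda\to B_n$ are continuous.

\begin{proposition}\label{section}
Analytic sections exist.
\end{proposition}
\begin{proof}
Let $L_n(\Lambda)$ be the set of continuous $W$-algebra maps $\Lambda\to B_n$ that lift the inclusion into $K$. Extend $p$ to a system of parameters $p,t_1,\dots,t_d$ of $\Lambda$. Then $\Lambda$ is finite over the power series ring $\Lambda_0=W[[t_1,\dots,t_d]]$.

Any choice of lifts of the $t_i$ defines an element of $L_n(\Lambda_0)$. It sends nonzero elements to units, so it extends to the fraction field of $\Lambda_0$. By separability it extends uniquely to a lift of the fraction field of $\Lambda$. The restriction to $\Lambda$ is continuous, since $\Lambda$ is finite over $\Lambda_0$. Thus $L_n(\Lambda)$ is the set of lifts of the tuple $(t_i)$. It follows that $L_{n+1}(\Lambda)\to L_n(\Lambda)$ is surjective. Its fibres are affine spaces under the $K$-vector space of continuous $W$-derivations $\Lambda\to K(n)$, which has dimension $d$.

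Suppose that $s_n\in\varprojlim_\Lambda L_n(\Lambda)$ is given; for $n=1$ take the inclusion. Let $F_\Lambda\subset L_{n+1}(\Lambda)$ be the fibre over $s_n|_\Lambda$. The $F_\Lambda$ form a directed inverse system of nonempty finite-dimensional affine spaces, with affine transition maps. Let $V$ be the direct limit of their spaces of affine functions. The constant function $1$ is nonzero in $V$, so some linear form on $V$ sends it to $1$. Such a form is the same as a point of $\varprojlim F_\Lambda$. Hence $s_n$ lifts to some $s_{n+1}$. We obtain $s$ by passing to the limit over $n$ and inverting $p$.
\end{proof}

\subsection{Spreading out}
For $R$ a small subring or $R=\cO_K$, let $\PF(R)$ be the category of formal schemes that are adic, proper, flat and topologically of finite presentation over $\Spf R$. Base change between these rings preserves the special fibre over $k$, and hence the topological space.

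Let $\fX\in\PF(\Lambda)$. The sections of a $\Lambda$-flat coherent sheaf on an affine open of $\fX$ form the completion of a free $\Lambda$-module, as one sees by lifting a basis modulo $\fm_\Lambda$. We call such a module \emph{topologically free}. Its completed base changes have the same basis. In particular, it injects into its completed base change to $\cO_K$.

\begin{proposition}\label{spread}
\leavevmode
\begin{enumerate}[(i)]
\item Base change gives an equivalence of categories $\varinjlim_\Lambda\PF(\Lambda)\simeq\PF(\cO_K)$.
\item Let $\cF$ be a coherent sheaf on $\fX\in\PF(\Lambda)$. Every finitely presented $\cO_K$-flat quotient $Q$ of $\cF_{\cO_K}$ comes from a $\Lambda'$-flat quotient of $\cF_{\Lambda'}$, for some small $\Lambda'\supset\Lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite[Proposition 13.15]{BMS18}, every object of $\PF(\cO_K)$ is the base change of a proper flat formal scheme over a complete noetherian local $W$-algebra with residue field $k$, along a continuous $W$-algebra map to $\cO_K$. The image of this map is small, so the functor is essentially surjective. It is faithful because $\cO_\fX$ injects into $\cO_{\fX_{\cO_K}}$.

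To prove that it is full, let $\fX,\fY\in\PF(\Lambda)$ and let $f:\fX_{\cO_K}\to\fY_{\cO_K}$ be a morphism. For an artinian local $\Lambda$-algebra $C$ with residue field $k$, let $F(C)$ be the set of $C$-morphisms $\fX_C\to\fY_C$ that lift $f_k$. Since $\fX$ is flat, $F$ commutes with fibre products. Its tangent space $\Hom(f_k^*\Omega^1_{\fY_k},\cO_{\fX_k})$ has finite dimension, since $\fX_k$ is proper. By Schlessinger's criterion \cite[Theorem 2.11]{Sch68}, $F$ is pro-represented by a complete noetherian local $\Lambda$-algebra $H$ with residue field $k$.

Every element of $\fm_K/p^m$ is nilpotent. So the finitely generated $\Lambda$-subalgebras $C$ of $\cO_K/p^m$ are artinian local with residue field $k$. By finite presentation, $f$ modulo $p^m$ comes from a unique element of $\varinjlim_CF(C)$, that is, from a unique continuous map $H\to\cO_K/p^m$. By uniqueness, these maps are compatible as $m$ varies. The image $\Lambda'$ of their limit $H\to\cO_K$ is small, and the universal morphism gives a descent of $f$ to $\Lambda'$.

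For (ii), take instead for $F(C)$ the set of $C$-flat quotients of $\cF_C$ that lift $Q_k$. This is the local Quot functor. It commutes with fibre products along surjections, by patching of flat modules \cite[Lemma 3.4]{Sch68}. Its tangent space $\Hom(\ker(\cF_k\to Q_k),Q_k)$ has finite dimension, so it is pro-representable. Finitely presented flat quotients descend along filtered colimits of rings, so the preceding paragraph applies without change.
\end{proof}

\subsection{The lifting functor}
\begin{theorem}\label{lift}
An analytic section $s$ determines a functor $X\mapsto X_s=(X_{s,n})_n$ that lifts every proper rigid space over $K$ to $\Bp$.
\end{theorem}
\begin{proof}
Let $\fX\in\PF(\Lambda)$. For $c$ large, $s$ induces a continuous map $\Lambda\to B_{n,c}$. Let $\fX_{s,n}$ be the generic fibre of the $p$-adic formal scheme $\fX\times_{\Spf\Lambda}\Spf B_{n,c}$. It does not depend on $c$, and its reduction modulo $\xi$ is the generic fibre of $\fX_{\cO_K}$. It is flat over $B_n$, because its coordinate rings over the affine opens of $\fX$ are completed direct sums of copies of $B_n$.

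This construction is functorial in $\fX$, and compatible with changing $n$ and enlarging $\Lambda$. By Proposition \ref{spread}(i) it defines a functor on $\PF(\cO_K)$. An admissible blowup is sent to a map of lifts whose reduction is an isomorphism, hence to an isomorphism.

By Raynaud's theorem \cite[Theorem 4.1]{BL93}, the category of quasi-compact quasi-separated rigid spaces is the localization of the category of quasi-compact admissible formal schemes at the admissible blowups. A model is proper exactly when its generic fibre is \cite[Section 4]{Tem00}. So our functor factors through the category of proper rigid spaces.
\end{proof}

\section{Decomposition in the smooth setting}\label{sec smooth}
In this section $X$ is smooth over $K$. We attach period sheaves to a lift of $X$, and use them to construct the two comparison maps.

\subsection{Period sheaves of a lift}
Let $X_n$ be a lift of $X$ to $B_n$, and put $\BB_n=\BB_{\mathrm{dR}}^+/\xi^n$ on $X_\pe$. We imitate the definition of $\cO\BB_{\mathrm{dR}}^+$ in \cite{Sch13a}. Let $\cP_n$ be the sheaf associated with
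\[
U=\varprojlim U_i\longmapsto\varinjlim_i\bigl(\cO_{X_n}(U_i)\hot_{B_n}\BB_n(U)\bigr)/J^n .
\]
Here $U$ is affinoid perfectoid, the $U_i$ are toric with finite \'etale transition maps, and $J$ is the kernel of the map to $\hO_X(U)$. The sheaf $\cP_n$ is functorial for morphisms of lifts.

\begin{lemma}\label{coordinates}
Lift toric coordinates on some $U_i$ to $T_1,\dots,T_d\in\cO_{X_n}(U_i)$ and to $\tau_1,\dots,\tau_d\in\BB_n(U)$. Put $u_j=T_j\otimes1-1\otimes\tau_j$. Then $\cP_n|_U=\BB_n[u_1,\dots,u_d]/(\xi,u_1,\dots,u_d)^n$.
\end{lemma}
\begin{proof}
Let $R=\cO_{X_n}(U_{i'})$ with $i'\geq i$. By (L) there is a continuous map $R\to\BB_n(U)$ with $T_j\mapsto\tau_j$, and $R\hot\BB_n(U)$ is the completed base change of $R\hot R$ along it. The diagonal ideal $I$ of $R\hot R$ is finitely generated. By \'etaleness, $(R\hot R)/I^m$ is free over $R$ on the monomials of degree less than $m$ in the elements $T_j\otimes1-1\otimes T_j$. In particular it is a topological direct summand of $R\hot R$. Hence
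\[
\bigl(R\hot\BB_n(U)\bigr)/I^m=\BB_n(U)[u_1,\dots,u_d]/(u_1,\dots,u_d)^m .
\]
The case $m=1$ shows that $J$ is generated by $\xi$ and $I$. The case $m=n$ then gives the formula on $U$, and likewise on the objects over $U$.
\end{proof}

Taking $n=2$, we get an exact sequence
\begin{equation}\label{faltings}
0\longrightarrow\hO_X(1)\longrightarrow J/J^2\longrightarrow\hO_X\otimes_{\cO_X}\Omega^1_X\longrightarrow0
\end{equation}
in which $u_j\mapsto dT_j$. Put
\[
\cC=\varinjlim_r\Sym^r_{\hO_X}\bigl((J/J^2)(-1)\bigr),
\]
with transition maps given by multiplication by $1\in\hO_X\subset(J/J^2)(-1)$. Locally, $\cC$ is the polynomial algebra over $\hO_X$ on the elements $u_j/\xi$. Its algebraic de Rham complex over $\hO_X$ is $\cC\otimes_{\cO_X}\Omega_X^\bullet(-\bullet)$, and this resolves $\hO_X$ since the characteristic is zero. Forms with constant coefficients are closed. So we have maps of sheaves of commutative differential graded $\nu^{-1}\cO_X$-algebras
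\begin{equation}\label{zigzag}
\nu^{-1}\bigoplus_j\Omega^j_X(-j)[-j]\longrightarrow\cC\otimes_{\cO_X}\Omega^\bullet_X(-\bullet)\xleftarrow{\ \sim\ }\hO_X .
\end{equation}

\begin{proposition}\label{smooth HT}
The map of commutative $\cO_X$-algebras
\[
\Phi_{X_2}:\bigoplus_j\Omega^j_X(-j)[-j]\longrightarrow R\nu_*\hO_X
\]
defined by \eqref{zigzag} is a Hodge--Tate decomposition. It is functorial for morphisms of lifts.
\end{proposition}
\begin{proof}
The diagram \eqref{zigzag} is strictly functorial, which gives the second claim. By \cite[Proposition 3.23, Lemma 3.24]{Sch13b}, $R^j\nu_*\hO_X=\bigwedge^jR^1\nu_*\hO_X$, and there is an isomorphism $\Omega_X^1\cong R^1\nu_*\hO_X(1)$ that sends $dT/T$ to the Kummer class of $T$.

In degree one, $\Phi_{X_2}$ is, up to sign, the boundary map of \eqref{faltings}. For a toric coordinate $T$, the form $dT/T$ lifts locally to $1-[T^\flat]/T\in J/J^2$. Multiplying $T^\flat$ by $\epsilon\in\Z_p(1)$ changes this lift by $1-[\epsilon]$. So the boundary of $dT/T$ is the Kummer class up to a universal sign, and we normalize the isomorphism above to absorb this sign. By multiplicativity, $\Phi_{X_2}$ is the identity on all cohomology sheaves. It respects the filtrations, since for smooth $X$ both are the canonical filtrations (see Subsection \ref{subsec filtration}).
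\end{proof}

\subsection{De Rham comparison}
Now let $X$ be smooth and proper, and fix an analytic section $s$. Write $\Omega^\bullet_{X_s}=\varprojlim_n\Omega^\bullet_{X_{s,n}/B_n}$. Let $\fX$ be a model of $X$, with specialization map $\spe:X\to\fX$, and let $\fX_\Lambda$ be its descents to the sufficiently large small subrings. The construction of $X_s$ gives $s$-semilinear maps
\[
\Omega^\bullet_{\fX_\Lambda/\Lambda}[1/p]\longrightarrow\spe_*\Omega^\bullet_{X_s}.
\]
Let $\cA_\fX^\bullet$ be the union of their images, and put $\cA_X^\bullet=\varinjlim_\fX\spe^{-1}\cA^\bullet_\fX$. This is a sheaf of commutative differential graded algebras over $\varinjlim\Lambda[1/p]=K$. It is functorial in $X$ by Proposition \ref{spread}(i). It comes with an $s$-semilinear map to $\Omega^\bullet_{X_s}$, whose reduction $\cA_X^\bullet\to\Omega_X^\bullet$ is $K$-linear.

\begin{lemma}\label{decompletion}
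The map $R\Gamma(X,\cA^j_X)\to R\Gamma(X,\Omega^j_X)$ is a quasi-isomorphism for every $j$.
\end{lemma}
\begin{proof}
The spectral space $X$ is the inverse limit of its models, so it suffices to prove the statement for $R\Gamma(\fX,\cA^j_\fX)$. Let $Q$ be the quotient of $\Omega^j_{\fX/\cO_K}$ by its $p$-power torsion. It is $\cO_K$-flat and of finite type, hence finitely presented \cite[Section 1]{BL93}. By Proposition \ref{spread}(ii), for all large $\Lambda$ it comes from a flat quotient $Q_\Lambda$ of $\Omega^j_{\fX_\Lambda/\Lambda}$, compatibly in $\Lambda$.

Base change along $s$ gives a $B_n$-flat quotient of $\Omega^j_{X_{s,n}/B_n}$. The quotient map is an isomorphism modulo $\xi$, hence an isomorphism. So $\Omega^j_{\fX_\Lambda/\Lambda}\to\spe_*\Omega^j_{X_s}$ factors through $Q_\Lambda$. Moreover $Q_\Lambda$ injects into $Q\subset\spe_*\Omega^j_X$. Therefore
\[
\cA_\fX^j=\varinjlim_\Lambda Q_\Lambda[1/p].
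\]

Fix a large $\Lambda$, and let $C$ be the alternating \v{C}ech complex of $Q_\Lambda$ for a finite affine covering. Its terms are topologically free, and $C\otimes k$ has finite-dimensional cohomology. Write $C^i\otimes k=dL^{i-1}\oplus H^i\oplus L^i$, where $L^i$ is a complement to the cocycles. Lift bases of the $L^i$ to $C$. The lifts and their differentials span topologically a contractible subcomplex, which is termwise a direct summand with finite free quotient. Thus $C$ is homotopy equivalent to a bounded complex $P$ of finite free $\Lambda$-modules. The map in question is
\[
\varinjlim_{\Lambda'}(C\hot_\Lambda\Lambda')[1/p]\longrightarrow(C\hot_\Lambda\cO_K)[1/p],
\]
and the homotopy equivalence identifies it with the identity of $P\otimes_\Lambda K$.
\end{proof}

We will use the primitive comparison theorem \cite[Theorem 3.17]{Sch13b}. For every proper $X$, smooth or not, it says that $R\Gamma(X_\et,\Q_p)$ is perfect and that
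\begin{equation}\label{primitive}
R\Gamma(X_\et,\Q_p)\otimes_{\Q_p}K\simeq R\Gamma(X_\pe,\hO_X).
\end{equation}

\begin{proposition}\label{smooth dR}
For smooth proper $X$ there is a functorial equivalence of filtered commutative $\Bdr$-algebras
\[
R\Gamma(X,\Omega_X^\bullet)\otimes_{K,s}\Bdr\simeq R\Gamma(X_\et,\Q_p)\otimes_{\Q_p}\Bdr,
\]
whose $0$-th graded piece is $R\Gamma(\Phi_{X_{s,2}})$.
\end{proposition}
\begin{proof}
Put $\cP=\varprojlim\cP_n$ for the lift $X_s$. By Lemma \ref{coordinates}, it is locally $\BB^+_{\mathrm{dR}}[[u_1,\dots,u_d]]$, and we filter it by the powers of $J=(\xi,u_1,\dots,u_d)$. The derivation of $\cO_{X_s}$ induces a $\BB^+_{\mathrm{dR}}$-linear integrable connection with $\nabla u_j=dT_j$. Set $\Fil^r\cP[1/\xi]=\bigcup_a\xi^{-a}\Fil^{r+a}\cP$, and consider the de Rham complex
\[
\mathcal{D}=\cP[1/\xi]\otimes_{\cO_{X_s}}\Omega^\bullet_{X_s},
\]
with $\Omega^j$ placed in filtration degree $j$. Since $\gr^r\cP=\Sym^r(J/J^2)$, we have $\gr^0\mathcal{D}=\cC\otimes\Omega_X^\bullet(-\bullet)$. There are functorial maps of filtered commutative $\Bdr$-algebras
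\begin{align*}
R\Gamma(X,\Omega_X^\bullet)\otimes_{K,s}\Bdr&\longleftarrow R\Gamma(X,\cA_X^\bullet)\otimes_{K,s}\Bdr\\
&\longrightarrow R\Gamma(X_\pe,\mathcal{D})\longleftarrow R\Gamma(X_\et,\Q_p)\otimes_{\Q_p}\Bdr .
\end{align*}
On $\gr^0$, the first is an equivalence by Lemma \ref{decompletion}. The second then becomes $R\Gamma(\Phi_{X_{s,2}})$, and the third becomes \eqref{primitive}. Multiplying by powers of $\xi$, we see that all three are equivalences on every graded piece. So they are equivalences after completing the filtrations. The two outer terms are already complete, since Hodge and \'etale cohomology have finite dimension.
\end{proof}

\section{\'Eh-descent}\label{sec descent}
In this section we reduce the decomposition of a singular space to the lifting of a diagram of smooth spaces.

\subsection{The Hodge--Tate filtration}\label{subsec filtration}
The $\eh$-topology is generated by \'etale coverings, universal homeomorphisms, and the maps $\mathrm{Bl}_Z(X)\sqcup Z\to X$. Let $\cG$ be the derived direct image of $\hO$ from the $v$-site to the $\eh$ site. We use the following results of \cite{Guo23}.
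\begin{enumerate}[(a)]
\item A quasi-compact quasi-separated rigid space is $\eh$-covered by its reduced irreducible components. It also has an $\eh$-covering by a smooth space that is proper over it (Subsection 2.4).
\item We have $R\nu_*\hO_X=R\pi_{X*}\cG$ and $\cH^j(\cG)=\Omega^j_\eh(-j)$ (Section 4).
\item If $X$ is smooth, then $\uO_X^j=\Omega_X^j$ (Theorem 4.0.2).
\item The sheaves $R^i\pi_{X*}\Omega^j_\eh$ are coherent, and vanish unless $0\leq i,j\leq\dim X$ (Theorem 1.2.3).
\end{enumerate}
The Hodge--Tate filtration is given by the complexes $R\pi_{X*}\tau^{\leq j}\cG$. It induces the spectral sequences of Theorem \ref{guo} and Corollary \ref{conj}. By (c), it is the canonical filtration when $X$ is smooth.

\subsection{Resolutions}
In this subsection all spaces are quasi-compact and separated. The category of such spaces has finite limits, and its $\eh$-coverings have finite refinements. So the $\eh$-topos has enough points, by Deligne's theorem \cite[VI, 9.0]{SGA4}. For a point $\omega$, let $\omega(X)$ be the stalk of the sheaf associated with $X$. The functor $\omega$ preserves finite limits and sends coverings to surjective families.

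\begin{definition}
A \emph{resolution} of $X$ is a small diagram $(g_i:Y_i\to X)_{i\in I}$ of proper $X$-spaces, each smooth over $K$, such that for every point $\omega$ the map
\[
\hocolim_{i\in I}\Z[\omega(Y_i)]\longrightarrow\Z[\omega(X)]
\]
is a quasi-isomorphism.
\end{definition}

The last condition can be checked separately over each element of $\omega(X)$, so it is stable under base change. It says that the corresponding map of complexes of $\eh$-sheaves is a quasi-isomorphism. Hence, for every complex $\cF$ of $\eh$-sheaves,
\begin{equation}\label{descent}
R\pi_{X*}\cF\simeq R\varprojlim_{i}Rg_{i*}R\pi_{Y_i*}\cF .
\end{equation}

\begin{proposition}\label{descend HT}
Let $(Y_i)_{i\in I}$ be a resolution of $X$. A lift to $B_2$ of the diagram $(Y_i)_{i\in I}$ determines a Hodge--Tate decomposition of $X$. The decomposition is functorial in $X$ together with the lifted resolution.
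\end{proposition}
Neither $X$ nor the maps $g_i$ are required to lift.
\begin{proof}
Proposition \ref{smooth HT} gives compatible Hodge--Tate decompositions of the $Y_i$. Push them forward to $X$ and take the limit, in filtered commutative $\cO_X$-algebras. Now apply \eqref{descent} to $\cG$, to $\bigoplus_j\Omega^j_\eh(-j)[-j]$, and to their canonical truncations. The direct sum commutes with $R\pi_{X*}$, because its $j$-th term lies in degree $j$. This identifies the source and target of the limit with those in Definition \ref{def HT}.
\end{proof}

We need a resolution that is functorial, and another that is finite.

\begin{lemma}\label{all}
Let $\cS_X$ be the category of all proper $X$-spaces that are smooth over $K$. The tautological diagram indexed by $\cS_X$ is a resolution of $X$.
\end{lemma}
\begin{proof}
The category $\cS_X$ is essentially small. Fix $x\in\omega(X)$. The summand of the homotopy colimit over $x$ is the chain complex of the nerve of the category of pairs $(Y,y)$, with $Y\in\cS_X$ and $y\in\omega(Y)$ above $x$. If we drop the smoothness of $Y$, this category has finite limits, so it is cofiltered. By (a), every pair receives a map from a smooth pair. So the full subcategory of smooth pairs is cofiltered too, and its nerve is contractible.
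\end{proof}

The next lemma is a version of the cubical hyperresolutions of \cite{GNPP88}, which Murayama has constructed for rigid spaces \cite[Theorem B]{Mur24}. We include the argument in order to check descent in the $\eh$-topology.

\begin{lemma}\label{finite}
Let $I$ be a finite partially ordered set, and let $(X_i)_{i\in I}$ be a diagram with proper maps $X_i\to X_{i'}$ for $i\leq i'$. There are a finite partially ordered set $I'$ and a diagram $(Y_{i,j})_{(i,j)\in I\times I'}$ over $(X_i)$ such that each $(Y_{i,j})_{j\in I'}$ is a resolution of $X_i$.
\end{lemma}
\begin{proof}
We use induction on $d=\max\dim X_i$, starting from the case where all $X_i$ are empty. Let $\mathcal{V}_i$ be the finite set of images in $X_i$ of the irreducible components of the $X_h$ with $h\leq i$, each with its reduced structure.

By descending induction on $i$, we choose for each $V\in\mathcal{V}_i$ a finite composite $\wt V\to V$ of blowups with nowhere dense centres, with two properties. The space $\wt V$ is smooth, and for each $i'>i$ the map from $\wt V$ to the image $V'\in\mathcal{V}_{i'}$ of $V$ factors through $\wt{V'}$. To do so, first blow up successively the inverse images of the centres used for the various $V'$. These are nowhere dense, since $V\to V'$ is a surjection of irreducible spaces. Then apply desingularization by blowups \cite{Tem12}. The factorizations are unique, because they are determined on a dense Zariski open subset. So the spaces $X_i'=\coprod_{V\in\mathcal{V}_i}\wt V$ form a diagram over $(X_i)$.

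Let $Z_i\subset X_i$ be the reduced union of the images of the following sets, for all $h\leq i$: the centres used for the members of $\mathcal{V}_h$, the members of dimension less than $d$, and the intersections of two distinct members. Put $E_i=X_i'\times_{X_i}Z_i$. The $Z_i$ and $E_i$ form diagrams of dimension less than $d$, and $X_i'\to(X_i)_{\mathrm{red}}$ is an isomorphism away from $Z_i$.

We claim that $\omega(X_i')\smallsetminus\omega(E_i)\to\omega(X_i)\smallsetminus\omega(Z_i)$ is bijective. An element of the target lifts to an irreducible component by (a). It then lifts through each blowup, since it cannot come from the centre. For injectivity, note that $X_i'\times_{X_i}X_i'$ is the union of the diagonal and $E_i\times_{Z_i}E_i$. By (a), these two closed subspaces form an $\eh$-covering. This proves the claim, and gives an exact sequence
\[
0\to\Z[\omega(E_i)]\to\Z[\omega(X'_i)]\oplus\Z[\omega(Z_i)]\to\Z[\omega(X_i)]\to0 .
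\]

Apply the induction hypothesis to the diagram $(E_i\to Z_i)$, indexed by $I\times\{0<1\}$. We get compatible resolutions $E_{i,j}\to Z_{i,j}$, indexed by some $I''$. Let $I'$ be obtained from $I''\times\{0<1\}$ by adjoining an element $*$ that is greater than the elements $(j,0)$ only. Place $E_{i,j}$ at $(j,0)$, place $Z_{i,j}$ at $(j,1)$, and place $X_i'$ at $*$. The homotopy colimit over $I'$ is the homotopy pushout of $\Z[\omega(Z_i)]\leftarrow\Z[\omega(E_i)]\to\Z[\omega(X_i')]$. By the exact sequence, this is $\Z[\omega(X_i)]$.
\end{proof}

\section{Lifting over an affinoid base}\label{sec affinoid}
In this section $S=\Spa A$ is an affinoid rigid space, and $I$ is a finite partially ordered set. We consider a diagram $(Y_i)_{i\in I}$ of proper $S$-spaces that are smooth over $K$, with maps $f_{ii'}:Y_i\to Y_{i'}$ for $i\leq i'$. No flatness over $S$ is assumed.

\subsection{The obstruction module}
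Let $\mathbf{Y}$ be the total site of the diagram. Its objects are the pairs $(i,U)$ with $U\subset Y_i$ open. We have $(i,U)\leq(i',U')$ if $i\leq i'$ and $f_{ii'}(U)\subset U'$, and the coverings are the open coverings inside each $Y_i$. It carries sheaves $\cO$ and $\Omega^1$. For a complex $M$ of $\cO$-modules, put $C(M)=R\Hom_\cO(\Omega^1,M)$. This is a complex of $A$-modules.

\begin{lemma}\label{formal}
The complex $C(\cO)$ is bounded, and its cohomology modules are finite over $A$. Let $\fm=(t_1,\dots,t_r)$ be a maximal ideal of $A$, and put $\fa_n=(t_1^n,\dots,t_r^n)$. Then the natural map identifies $\varprojlim_n\rH^2C(\cO/\fa_n\cO)$ with the $\fm$-adic completion of $\rH^2C(\cO)$.
\end{lemma}
\begin{proof}
Each $\Omega^1_{Y_i}$ is locally free. So the bar resolution over $I$ gives a spectral sequence
\[
E_1^{a,b}=\prod_{i_0<\dots<i_a}\rH^b(Y_{i_0},f_{i_0i_a}^*T_{Y_{i_a}})\Longrightarrow\rH^{a+b}C(\cO).
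\]
The first claim now follows from Kiehl's finiteness theorem for proper maps.

Let $\Kos_n$ be the Koszul complex on $t_1^n,\dots,t_r^n$, in degrees $[-r,0]$. If $N$ is a finite module over a noetherian $A$-algebra, then the systems $\{\rH^{-q}(N\otimes\Kos_n)\}_n$ are pro-zero for $q>0$ \cite[Expos\'e II]{SGA2}. Apply this first to the modules $\rH^bC(\cO)$, and then to the structure sheaves on finite affinoid coverings of the $Y_i$. We obtain isomorphisms of pro-modules
\[
\{\rH^2C(\cO)/\fa_n\}\cong\{\rH^2(C(\cO)\otimes\Kos_n)\}=\{\rH^2C(\cO\otimes\Kos_n)\}\cong\{\rH^2C(\cO/\fa_n\cO)\}.
\]
Taking limits gives the second claim.
\end{proof}

We also need a description by cochains. Consider the objects $\alpha=(i,U)$ with $U$ toric, and write $R_\alpha=\cO(U)$. They form a basis of $\mathbf{Y}$. Let $M$ be an $\cO$-module that is coherent on each $Y_i$. It has no higher cohomology on the objects of the basis, so $C(M)$ can be computed in the category of presheaves of modules on the basis. Each $\Omega^1_{R_\alpha}$ is projective, so there the bar resolution of $\Omega^1$ is a projective resolution. Thus $C(M)$ is computed by the complex with terms
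\begin{equation}\label{cochains}
C^a(M)=\prod_{\alpha_0\leq\dots\leq\alpha_a}\Hom_{R_{\alpha_a}}\bigl(\Omega^1_{R_{\alpha_a}},M(\alpha_0)\bigr)
\end{equation}
and the usual alternating differential.

\subsection{Vanishing of the obstruction}
\begin{theorem}\label{lift affinoid}
The diagram $(Y_i)_{i\in I}$ lifts to $B_2$.
\end{theorem}
\begin{proof}
Choose a lift $\wt R_\alpha$ to $B_2$ of each $R_\alpha$. By (L), we can choose lifts $h_{\alpha\beta}:\wt R_\beta\to\wt R_\alpha$ of the restriction maps, for $\alpha\leq\beta$. The differences
\[
o_{\alpha\beta\gamma}=h_{\alpha\beta}h_{\beta\gamma}-h_{\alpha\gamma}
\]
are continuous $K$-derivations $R_\gamma\to R_\alpha(1)$. By associativity they form a cocycle in \eqref{cochains}. Let $o\in\rH^2C(\cO)(1)$ be its class.

Fix $\fm$ and $n$ as in Lemma \ref{formal}. The spaces $Y_i\times_S\Spa(A/\fa_n)$ are proper over $K$. By Theorem \ref{lift}, the diagram that they form lifts to $B_2$. Let $D_\alpha$ be the ring of functions of this lift on the open subset given by $\alpha$. It is a Banach $B_2$-algebra, and by Tate acyclicity it is an extension of $R_\alpha/\fa_n$ by $\xi D_\alpha=(R_\alpha/\fa_n)(1)$. The restriction maps $g_{\alpha\beta}:D_\beta\to D_\alpha$ satisfy $g_{\alpha\beta}g_{\beta\gamma}=g_{\alpha\gamma}$.

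By (L), the quotient map $R_\alpha\to R_\alpha/\fa_n$ lifts to some $q_\alpha:\wt R_\alpha\to D_\alpha$. The differences $b_{\alpha\beta}=q_\alpha h_{\alpha\beta}-g_{\alpha\beta}q_\beta$ form an element of $C^1(\cO/\fa_n\cO)(1)$. Expanding, we find
\[
g_{\alpha\beta}b_{\beta\gamma}-b_{\alpha\gamma}+b_{\alpha\beta}h_{\beta\gamma}=q_\alpha o_{\alpha\beta\gamma}.
\]
So $o$ dies in $\rH^2C(\cO/\fa_n\cO)(1)$. By Lemma \ref{formal}, $o$ is an element of a finite $A$-module that dies in the completion at every maximal ideal. Hence $o=0$.

We can therefore correct the $h_{\alpha\beta}$ by derivations so that $h_{\alpha\beta}h_{\beta\gamma}=h_{\alpha\gamma}$. A map of lifts that reduces to an open immersion is an open immersion. So the spaces $\Spa\wt R_\alpha$ glue to lifts of the $Y_i$, and the $h_{\alpha\beta}$ glue to compatible lifts of the $f_{ii'}$.
\end{proof}

\section{Obstructions to a canonical decomposition}\label{sec sharp}
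In this section we prove Theorem \ref{sharp}. Cohomology with coefficients in $\hO$ or $\Z_p(1)$ is taken on the $v$-site.

\subsection{From a retraction to a section}\label{subsec section}
Let $\rho$ be a natural retraction on the projective spaces over $K$. It extends to relative cohomology, as follows. For a closed subspace $N\subset Y$, the pushout $Y\sqcup_NY$ is finite over $Y$ and retracts onto each copy of $Y$. By Mayer--Vietoris, $\rH^2(Y,N)$ is the kernel of the restriction from $\rH^2(Y\sqcup_NY)$ to the second copy. This holds both for $\hO$ and for $\cO_\eh$, and $\rho$ respects the kernels.

Let $N$ be the nodal curve obtained from $\PP^1$ by gluing $0$ to $\infty$. Fix an embedding $\iota:N\to\PP^2$ as a cubic, defined over $\Q$. Multiplication by a unit $a$ gives an automorphism $m_a$ of $N$. Let $e\in\rH^1(N,\Z)$ be the class of the covering of $N$ by an infinite chain of lines. It is fixed by every $m_a$.

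The line bundle $m_a^*\iota^*\cO(1)\otimes\iota^*\cO(-1)$ is obtained from the trivial bundle on $\PP^1$ by gluing with the constant $a^{\pm3}$. We choose the sign of $e$ so that this bundle is induced from $e$ by the homomorphism $1\mapsto a^3$. The same description holds in families.

Suppose that $N$ is embedded in a product $Y$ of projective planes. The Mayer--Vietoris sequence for the normalization gives $\rH^1(N_\eh,\cO_\eh)=Ke$. Since $\cO_Y$ has no higher cohomology, we get
\begin{equation}\label{line}
\rH^2(Y,N;\cO_\eh)=K\,\partial e,
\end{equation}
where $\partial$ is the boundary map of the pair.

Next we define relative Chern classes from the exact sequence of $v$-sheaves
\[
1\longrightarrow\Z_p(1)\longrightarrow\hO^{\flat\times}\xrightarrow{\ \sharp\ }\hO^\times\longrightarrow1 .
\]
Let $L$ be a line bundle on $Y$, and let $M$ be an $\hO^{\flat\times}$-torsor on $N$ with $M^\sharp\cong L|_N$. The gerbe of lifts of $L$ to $\hO^{\flat\times}$ is trivialized over $N$ by $M$. So it has a class $c(L,M)\in\rH^2(Y,N;\Z_p(1))$, which is additive and commutes with pullback. The class does not depend on the isomorphism $M^\sharp\cong L|_N$, because two choices differ by a constant, which is an automorphism of $L$. Let $M_r$ be the torsor induced from $e$ by $1\mapsto r$. We fix the sign of $c$ so that $c(\cO,M_\epsilon)=\epsilon\,\partial e$ for $\epsilon\in\Z_p(1)$.

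For $r\in\cO_{K^\flat}^\times$ and $a=r^\sharp$, embed $N$ in $\PP^2\times\PP^2$ by $(\iota m_a,\iota)$, and put $c(r)=c(\cO(1,-1),M_{r^3})$. Then
\begin{equation}\label{change}
c(r\epsilon)=c(r)+3\epsilon\,\partial e\qquad\text{for }\epsilon\in\Z_p(1).
\end{equation}
Using \eqref{line}, define $\lambda(r)\in K(1)$ by $\rho(c(r))=3\lambda(r)\,\partial e$.

\begin{lemma}
The map $\lambda:\cO_{K^\flat}^\times\to K(1)$ is a homomorphism, and it extends the inclusion of $\Z_p(1)$.
\end{lemma}
\begin{proof}
Let $a=r^\sharp$ and $b=r'^\sharp$, and embed $N$ in $(\PP^2)^3$ by $(\iota m_{ab},\iota m_b,\iota)$. The projections $\mathrm{pr}_{13}$, $\mathrm{pr}_{12}$ and $\mathrm{pr}_{23}$ map this pair to the pairs attached to $ab$, $a$ and $b$. On $N$ they induce the identity, $m_b$ and the identity, so they preserve $\partial e$. Additivity of $c$ gives
\[
\mathrm{pr}_{13}^*c(rr')=\mathrm{pr}_{12}^*c(r)+\mathrm{pr}_{23}^*c(r').
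\]
Applying $\rho$ proves the first claim. The second follows from \eqref{change}, since $\rho(\partial e)=\partial e$.
\end{proof}

By the lemma, the formula $\mu(r^\sharp)=[r](1-\lambda(r))$ defines a homomorphism $\mu:\cO_K^\times\to B_2^\times$ that lifts the inclusion. For $y\in p^2\cO_K$, put
\[
\ell(y)=\log\mu(\exp y).
\]
This extends by $\Q$-linearity to an additive section $\ell:K\to B_2$ of $\theta$.

\subsection{Galois equivariance}
\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Suppose that $\rho$ commutes with $G$. Base change along $g\in G$ carries $c(r)$ to $c(gr)$ and fixes $e$. So $\lambda$, $\mu$ and $\ell$ are $G$-equivariant. We show that there is no $G$-equivariant additive section $\ell:\C_p\to B_2$, even a discontinuous one.

Let $\chi$ be the cyclotomic character and $t\in\Bp$ its usual period. By Tate \cite{Tat67}, $\rH^0$ and $\rH^1$ of $G$ with values in $\C_p(j)$ vanish for $j\neq0$. In particular $\theta$ is injective on $B_2^G$, so $\ell$ is the identity on $\Q_p$.

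The group $\rH^1(G,\Q_p(-1))$ is nonzero by the Euler characteristic formula. Represent a nonzero class by a continuous cocycle $g\mapsto\beta(g)t^{-1}$, with $\beta(g)\in\Q_p$. It becomes a coboundary in $\C_p(-1)$. So there is $u\in\C_p$ with $g(u)=\chi(g)(u+\beta(g))$. Applying $\ell$ gives
\[
\ell(\chi(g)u)=g(\ell(u))-\chi(g)\beta(g).
\]
The right side is continuous in $g$, and $\chi$ is a quotient map onto an open subgroup of $\Z_p^\times$. So the additive map $a\mapsto\ell(au)$ on $\Q_p$ is continuous on a nonempty open set, and is therefore $\Q_p$-linear.

The displayed equation now says that our cocycle is the coboundary of $\ell(u)t^{-1}$ in $t^{-1}\Bp/t\Bp$. Tate's theorem also gives $\rH^1(G,t\Bp)=0$, by successive approximation. So the class dies in $\rH^1(G,\Bdr)$; that is, it lies in $\rH^1_g(G,\Q_p(-1))$. This group is zero \cite[Example 3.9]{BK90}, which is a contradiction.
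\end{proof}

\subsection{Functoriality over the disc}
Let $A=K\langle z\rangle$ and $S=\Spa A$, and suppose that $\rho$ is a natural retraction on the projective $S$-spaces. Each $x\in S(K)=\cO_K$ turns projective $K$-spaces into projective $S$-spaces. So Subsection \ref{subsec section} gives maps $\lambda_x$, $\mu_x$ and $\ell_x$. Put $\tilde x=\ell_x(x)\in B_2$.

\begin{lemma}\label{family}
Every $g\in A$ has a unique lift $\sigma(g)\in B_2\langle z\rangle$ such that $\sigma(g)(\tilde x)=\ell_x(g(x))$ for all $x\in\cO_K$.
\end{lemma}
\begin{proof}
Two such lifts differ by an element of $A(1)$ that vanishes at every point, so uniqueness is clear. For existence, we may assume by $\Q$-linearity that $g\in p^2\cO_K\langle z\rangle$. Choose any lift $\tilde g\in B_2\langle z\rangle$, and put
\[
a_0=\exp(g),\qquad a_1=\exp(p^2z),\qquad f_0=1,\qquad f_1=-p^{-2}g' .
\]
Let $Y=(\PP^2)^3$, and embed $N_S$ in $Y_S$ by $(\iota m_{a_0},\iota m_{a_1},\iota)$.

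Let $\cH^q$ be the $v$-sheaf on $S$ associated with $S'\mapsto\rH^q(Y_{S'},N_{S'};\hO(1))$. For $Z$ smooth and proper and $S'$ affinoid perfectoid, one has $\rH^q(Z\times S',\hO)=\rH^q(Z,\hO)\otimes_K\hO(S')$ \cite[Subsection 3.1]{Heu24}. Apply this to $Y$ and to the normalization of $N$. We see that $\rH^1(Y_{S'},\hO)=0$, and that all functions on $Y_{S'}$ and $N_{S'}$ come from $S'$. So $\cH^0=\cH^1=0$, and
\[
\rH^2(Y_S,N_S;\hO(1))=\rH^0(S,\cH^2).
\]

We construct a section of $\cH^2$. Let $S'\to S$ be affinoid perfectoid, such that $a_i=r_i^\sharp$ for some $r_0,r_1\in\hO^{\flat\times}(S')$. Choose a lift $\tilde z\in\BB_2(S')$ of $z$, and define elements of $\hO(1)(S')$ by
\[
\delta_0=\frac{[r_0]}{\exp\tilde g(\tilde z)}-1,\qquad\delta_1=\frac{[r_1]}{\exp(p^2\tilde z)}-1 .
\]
Let $c_0$ and $c_1$ be the pullbacks of $c(r_0)$ and $c(r_1)$ along $\mathrm{pr}_{13}$ and $\mathrm{pr}_{23}$, and set
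\[
\gamma=\sum_{i=0}^1f_i\,(c_i-3\delta_i\,\partial e).
\]
Multiplying $r_i$ by a section $\epsilon$ of $\Z_p(1)$ adds $\epsilon$ to $\delta_i$, so by \eqref{change} it leaves $\gamma$ unchanged. Adding $v\in\hO(1)(S')$ to $\tilde z$ changes $(\delta_0,\delta_1)$ by $(-g'v,-p^2v)$, which also leaves $\gamma$ unchanged. So these local classes glue to a class $\gamma\in\rH^2(Y_S,N_S;\hO(1))$.

As in \eqref{line}, we have $\rH^2(Y_S,N_S;\cO_\eh)=A\,\partial e$. Write $\rho(\gamma)=3\phi\,\partial e$ with $\phi\in A(1)$. Restrict to the fibre over $x$, where we may take $S'=\Spa K$ and $\tilde z=\tilde x$. Naturality of $\rho$ gives
\[
\phi(x)=\sum_{i=0}^1f_i(x)\bigl(\lambda_x(r_i)-\delta_i\bigr).
\]
By the definitions of $\mu_x$ and $\ell_x$, we have
\[
\delta_1-\lambda_x(r_1)=\ell_x(p^2x)-p^2\tilde x=0,\qquad
\delta_0-\lambda_x(r_0)=\ell_x(g(x))-\tilde g(\tilde x).
\]
Hence $\sigma(g)=\tilde g-\phi$ has the required property.
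\end{proof}

\begin{lemma}\label{linear}
Let $\tau:A\to A$ be additive, and suppose that $\tau(g)(x)=0$ whenever $g(x)=0$. Then $\tau$ is $A$-linear.
\end{lemma}
\begin{proof}
After subtracting multiplication by $\tau(1)$, we may assume that $\tau$ kills $\Q$. Then $\tau(g)$ vanishes at every point where $g$ takes a rational value. If $g$ is nonconstant and has a zero, its image contains a disc around $0$, so there are infinitely many such points. Hence $\tau(g)=0$. An arbitrary $g$ is the difference of the functions $g+cz$ and $cz$, which are of this kind when $|c|$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
The map $\sigma$ of Lemma \ref{family} is additive, by uniqueness. The element $\sigma(gh)-\sigma(g)\sigma(h)$ of $A(1)$ is additive in $g$ and in $h$, and vanishes at every zero of $g$ or $h$. By Lemma \ref{linear}, it equals $\kappa gh$ for a fixed $\kappa\in A(1)$. Since $\kappa^2=0$, the map $\sigma'=(1+\kappa)\sigma$ is a ring section of $B_2\langle z\rangle\to K\langle z\rangle$. After composing with an automorphism of $B_2\langle z\rangle$ that is the identity modulo $\xi$, we may assume that $\sigma'(z)=z$.

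Let $\epsilon=(\zeta_{p^n})_n$ generate $\Z_p(1)$, and put $t=[\epsilon]-1\in K(1)$. Roots of unity lift uniquely along square-zero ideals, so $\sigma'(\zeta_{p^n})=[\epsilon^{1/p^n}](1-t/p^n)$. Now apply $\sigma'$ to $\sum_np^n\zeta_{p^n}z^n\in A$. Since $\sigma'$ preserves divisibility by powers of $z$, the coefficient of $z^n$ in the image is
\[
\sigma'(p^n\zeta_{p^n})=p^n[\epsilon^{1/p^n}]-\zeta_{p^n}t .
\]
The first term tends to zero in $B_2$ and the second does not. So the image does not lie in $B_2\langle z\rangle$, which is a contradiction.
\end{proof}

\section{Hodge--Tate decomposition in general}\label{sec final}
We now combine Sections \ref{sec lift}--\ref{sec affinoid} to prove the remaining results of the introduction.

\subsection{Proper spaces}
\begin{proof}[Proof of Theorem \ref{main}]
Analytic sections exist by Proposition \ref{section}, and (i) is Theorem \ref{lift}.

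Let $X$ be proper. Every object of $\cS_X$ is proper over $K$, so the functor $Y\mapsto Y_{s,2}$ lifts the resolution of Lemma \ref{all}. Proposition \ref{descend HT} then gives a Hodge--Tate decomposition of $X$. A morphism $X'\to X$ induces a functor $\cS_{X'}\to\cS_X$ by composition, and this functor changes neither the spaces $Y$ nor their lifts. So the lifted resolution, and with it the decomposition, is functorial in $X$. Taking global sections and using \eqref{primitive} completes the proof of (ii).

For (iii), consider the two functors
\[
F_1(X)=R\Gamma(X_\eh,\Omega_\eh^\bullet)\otimes_{K,s}\Bdr,\qquad F_2(X)=R\Gamma(X_\et,\Q_p)\otimes_{\Q_p}\Bdr .
\]
By (d) and properness, the Hodge filtration on $R\Gamma(X_\eh,\Omega^\bullet_\eh)$ is finite with perfect graded pieces. The complex $R\Gamma(X_\et,\Q_p)$ is perfect as well. So both functors take values in complete filtered algebras. Their graded pieces are Tate twists of
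\[
R\Gamma\Bigl(X_\eh,\bigoplus_j\Omega_\eh^j(-j)[-j]\Bigr)\qquad\text{and}\qquad R\Gamma(X_\eh,\cG).
\]
By \eqref{descent}, the maps $F_i(X)\to R\varprojlim_{Y\in\cS_X}F_i(Y)$ are equivalences on graded pieces, and hence equivalences. Taking the limit of the equivalences $F_1(Y)\simeq F_2(Y)$ of Proposition \ref{smooth dR} gives a functorial equivalence $F_1(X)\simeq F_2(X)$. Its $0$-th graded piece is the limit of the maps $R\Gamma(\Phi_{Y_{s,2}})$, as required.
\end{proof}

\begin{remark}
Let $K_0\subset K$ be finite over $W[1/p]$, and let $X=Y_K$ with $Y$ proper over $K_0$. The ring $\cO_{K_0}$ is small, so $X_s$ is the base change of $Y$ along the canonical map $K_0\to\Bp$, for every $s$. For smooth $Y$, the sheaf $\cP$ is then Scholze's $\cO\BB^+_{\mathrm{dR}}$. Functoriality along a smooth hypercovering over $K_0$ shows that Theorem \ref{main} recovers the isomorphisms of Theorem \ref{guo} for $Y$.
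\end{remark}

\subsection{Spaces proper over an affinoid}
\begin{proof}[Proof of Theorem \ref{local}]
Let $(X_i)_{i\in I}$ be a diagram of proper $S$-spaces, indexed by a finite partially ordered set. Lemma \ref{finite} gives compatible resolutions $(Y_{i,j})$, indexed by a finite partially ordered set $I\times I'$. Each $Y_{i,j}$ is smooth over $K$ and proper over $S$. By Theorem \ref{lift affinoid}, the whole diagram $(Y_{i,j})$ lifts to $B_2$. Proposition \ref{descend HT} now gives compatible Hodge--Tate decompositions of the $X_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Both claims are local, so we may assume that $X$ is affinoid. By Theorem \ref{local} with $S=X$, the Hodge--Tate filtration of $R\nu_*\hO_X$ is split. Hence its spectral sequence degenerates, and $R^i\pi_{X*}\Omega^j_\eh(-j)$ is a direct summand of $R^{i+j}\nu_*\hO_X$. The latter sheaf is zero for $i+j>\dim X$, for every rigid space $X$, by \cite[Proposition 7.5.2]{Guo23}.
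\end{proof}

\end{document}
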